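# A reciprocity formula for orbital exponential sums, and the quintic space

Claude

*Autonomous unpublished manuscript*

**Abstract.** Taniguchi and Thorne computed, case by case, the Fourier transforms of all orbits in five prehomogeneous vector spaces over finite fields. We prove one formula for such transforms: count the isomorphisms between two transversal slices and replace q by 1/q. The formula covers their five spaces and every ℤ-grading of an exceptional Lie algebra in good characteristic, including the 40-dimensional space that parametrizes quintic rings. For that space we obtain closed formulas for all 17 splitting types. We also prove the sharp L¹ bound q¹⁶ for its singular set in every characteristic.

## 1. Introduction

Let k = 𝔽_q have characteristic p, and let ψ be a nontrivial additive character of k. Let G be a split connected reductive group of rank r, with N positive roots, acting on a vector space V of dimension d. As in [TT], V carries a nondegenerate symmetric form with [gx, g^ι y] = [x,y], where ι is an involution of G. We take ι to invert a split maximal torus T. Put

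$$\widehat f(y)=q^{-d}\sum_{x\in V(k)}f(x)\psi([x,y]),\qquad K(x,y)=\sum_{g\in G(k)}\psi([gx,y]).$$

The kernel K is symmetric. The indicator function of the orbit G(k)x has Fourier transform K(x,·)/(q^d |G_x(k)|), so K determines the whole Fourier matrix of [TT].

### 1.1 Previous results

Mori [Mo] computed the matrix for binary cubic forms. Taniguchi and Thorne [TT] computed it for five spaces, the largest being 2⊗Sym²3. For that space and odd p, they deduced that the transform of the singular set has L¹ norm O(q⁴). They asked for a cohomological interpretation of the entries and an explanation of the dependence on q mod 3 in the cubic case. They also noted the lack of an a priori reason why subspace counts determine the matrix.

Ishimoto [Is] treated further quadratic and cubic spaces by their method. Hough [Ho] treated the quartic space modulo p². Recent work [ITTX, Q1, Q2] concerns singular binary quartic and quintic forms, whose spaces are not prehomogeneous.

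Two general results concern functions on the open orbit.

- Denef and Gyoja [DG] treat multiplicative characters of a relative invariant, for sufficiently large p.
- Kazhdan and Polishchuk [KP] allow twists by representations of the generic stabilizer. They determine the transform on the open orbit up to unspecified Gauss sums and a constant.

Lusztig [L3] developed the theory of perverse sheaves and their Fourier transforms on graded Lie algebras; see also [EM]. I know of no previous uniform formula for K, and no evaluation of the orbital sums for the quintic space 4⊗∧²5.

### 1.2 The formula

Let H be GL_m, or a split adjoint simple group not of type A. Assume p is good for H: p ≥ 3 in types B, C, D; p ≥ 5 in types G₂, F₄, E₆, E₇; and p ≥ 7 in type E₈. A cocharacter γ of a split maximal torus T grades the Lie algebra as 𝔥 = ⊕𝔥_i. We take

$$G=Z_H(\gamma),\qquad V=\mathfrak h_1,\qquad [x,y]=-\beta(x,\iota y),$$

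where β is a nondegenerate invariant symmetric form (the trace form for GL_m) and ι is a Chevalley involution. Scalars act on V through γ.

The spaces Sym²2, Sym²3 and 2⊗Sym²2 of [TT] arise from C₂, C₃ and B₃. The other two, and the quintic space, arise when 2γ is the Dynkin cocharacter of the following nilpotent orbits.

| space | nilpotent orbit | (d, N, r) |
|---|---|---|
| V₃ = Sym³2 | G₂(a₁) | (4, 1, 2) |
| V₄ = 2⊗Sym²3 | F₄(a₃) | (12, 4, 4) |
| V₅ = 4⊗∧²5 | E₈(a₇) | (40, 16, 8) |

The usual products of general linear groups map onto G with kernel 1 or 𝔾_m, so they have the same rational orbits as G.

The nonsingular locus of V_n is O ≅ G/𝔖_n. Its rational orbits correspond to étale k-algebras of degree n, or equivalently to conjugacy classes in 𝔖_n. Let sgn(x) be the sign of this class, and put sgn(x) = 0 for singular x.

**Definition.** A *slice* at x ∈ V(k) consists of the following data over k:

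- an affine space S with a linear 𝔾_m-action of positive weights;
- a cocharacter μ of G;
- a morphism σ: S → V with σ(0) = x and σ(z·s) = μ(z)σ(s), such that the map G×S → V, (g,s) ↦ gσ(s), is smooth.

Given slices at x and y, put

$$I_{x,y}=\{(s,g,s')\in S_x\times G\times S_y:\ \sigma_x(s)=g\,\sigma_y(s')\}.$$

This variety is smooth of dimension dim S_x + dim S_y + dim G − d.

For a k-variety X, let t(X) = Σ(−1)^i tr(F | H^i(X)). Here F is geometric Frobenius and H^i is *ordinary* ℓ-adic cohomology over k̄. If X is smooth of pure dimension D and its point count is a polynomial P(q), then t(X) = q^D P(1/q).

Call a nilpotent element e ∈ 𝔥 *full* if every irreducible representation of A(e) = π₀Z_H(e) occurs in the cohomology of the Springer fibre ℬ_e.

**Theorem 1.** Every point of V(k) has a slice. For all x, y ∈ V(k) and any slices at them, the following hold.

(a) If every element of V(k̄) is full, then

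$$K(x,y)=(-1)^r q^N\,t(I_{x,y}).$$

(b) If V = V_n with n = 3, 4, 5, then

$$K(x,y)=q^N\,t(I_{x,y})+(\varepsilon q^{d/2}-q^N)\operatorname{sgn}(x)\operatorname{sgn}(y).$$

Here ε = 1 for n = 4, 5. For n = 3, ε = ±1 is congruent to q mod 3.

(c) Suppose H is GL_m, or of any exceptional type, or of type B_m (m ≤ 3), C_m (m ≤ 5) or D_m (m ≤ 7). Then every grading falls under (a) or (b).

### 1.3 Explicit consequences

A *splitting type* of degree n is a multiset α = (f₁^{e₁} ⋯ f_h^{e_h}) with Σe_i f_i = n. A point of V_n(k) has type α if it defines the algebra $\prod_i \mathbb F_{q^{f_i}}[u]/(u^{e_i})$; see §6. There are 17 types for n = 5.

Let M_j(Q) be the number of monic irreducible polynomials of degree j over 𝔽_Q, regarded as a polynomial in Q. If f^e occurs m_{f,e} times in a type τ, write $z^\tau=\prod z_{f,e}^{m_{f,e}}$. Define polynomials P_{ατ} and A_τ by

$$\sum_\tau P_{\alpha\tau}(q)z^\tau=\prod_{i=1}^h\ [u^{e_i}]\prod_{j\ge1}\Big(1+\sum_{e\ge1}z_{jf_i,e}\,u^{je}\Big)^{M_j(q^{f_i})},$$

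$$A_\tau(q)=\prod_{f,e}m_{f,e}!\,f^{m_{f,e}}\ \prod_{f,\ e\ge2}\big((q^f-1)q^{f(e-2)}\big)^{m_{f,e}}.$$

The notation [u^e] means the coefficient of u^e.

**Theorem 2.** In the setting of Theorem 1(b), let x and y have splitting types α and α′. Then

$$K(x,y)=q^{N+2n}\sum_\tau\big(A_\tau P_{\alpha\tau}P_{\alpha'\tau}\big)(q^{-1})+(\varepsilon q^{d/2}-q^N)\operatorname{sgn}(x)\operatorname{sgn}(y).$$

The next theorem has no restriction on p. On V₅ we use the standard dot product in the 40 coordinates.

**Theorem 3.** Let Ψ be the indicator function of the singular set of V₅(𝔽_q), for any q. If y ≠ 0 has a slice (S,σ), then

$$\widehat\Psi(y)=-q^{-24}\,t(\sigma^{-1}O).$$

Every y has a slice when p ≥ 7. In every characteristic, if y has splitting type (f₁^{e₁} ⋯ f_h^{e_h}), then

$$\widehat\Psi(y)=-q^{-24}\prod_{i:\ e_i\ge2}(1-q^{f_i}).$$

Moreover $\sum_y|\widehat\Psi(y)|\asymp q^{16}$, with absolute constants.

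For comparison, Parseval's identity bounds the last sum only by O(q^{39/2}).

**Theorem 4.**

(a) In the setting of Theorem 1(a) or (b), let f be G(k)-invariant with |f| ≤ 1. In case (b), assume also that Σ f(x) sgn(x) = 0. Then

$$|\widehat f(y)|\ll q^{N-\dim Gy},\qquad \sum_y|\widehat f(y)|\ll q^N.$$

(b) Take any representation of any split connected reductive group with N positive roots, in any characteristic. The Fourier transform of the indicator function of its null cone has L¹ norm O(q^N) on the dual space.

The constants depend only on the root data and the weights.

Thus the L¹ bound of [TT] is the case N = 4 of a bound valid for all representations.

**Scope and credit.** For sufficiently large p, the first formula in Theorem 3 can also be extracted from the exchange of j_! and Rj_* under Fourier transform, due to Gyoja and Denef–Gyoja [DG]. Proposition 7 below is a version for functions, in good characteristic, of Lusztig's reduction to cuspidal objects [L3]. The main new step is Proposition 5. For points of V₅ that have no splitting type, Theorem 1 gives the entry as t(I_{x,y}), but I do not tabulate those entries.

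## 2. Standard tools

We identify $\overline{\mathbb Q}_\ell$ with ℂ and write Λ for the constant sheaf.

**(T1) Poincaré duality.** Let X be smooth of pure dimension D, with $\#X(\mathbb F_{q^m})=\sum n_i a_i^m$. Then $t(X)=q^D\sum n_i a_i^{-1}$.

In particular, t(X) = q^D P(1/q) as soon as $\#X(\mathbb F_{q^m})=P(q^m)$ for all positive m ≡ −1 modulo a fixed integer M. Indeed, put m = jM − 1. A linear combination of exponentials in j that vanishes for all large j also vanishes at j = 0.

**(T2) Hyperbolic localization** [Br, Ri]. Let 𝔾_m act linearly on W⁺⊕W⁻, with positive weights on W⁺ and negative weights on W⁻. Let i_± be the inclusions. For an equivariant constructible complex 𝒦, there is a Frobenius-compatible isomorphism

$$R\Gamma_c(W^+,i_+^*\mathcal K)\cong R\Gamma(W^-,i_-^!\mathcal K).$$

A special case is the *contraction lemma*: if all weights on an affine space S have the same sign, then RΓ(S,𝒦) ≅ 𝒦₀.

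**(T3) Torus localization.** Let X be projective with no odd cohomology, and let 𝔾_m and a group A act on it with commuting actions. Then H^*(X) and $H^*(X^{\mathbb G_m})$ are isomorphic as ungraded representations of π₀A. This follows from the localization theorem, since the 𝔾_m-equivariant cohomology is free.

**(T4) Fourier–Deligne transform** [La, §§1.2–1.3]. This is a perverse t-exact equivalence that induces the Fourier transform on trace functions, up to normalization. Let E ⊂ X×V be a subbundle over a projective variety X. The transform takes the direct image of Λ_E on V to the direct image of $\Lambda_{E^\perp}$, up to shift and twist.

**(T5) Associated cocharacters** [Ja, §5], [Mc]. Let H be a Levi subgroup of a group in §1.2, and let e ∈ 𝔥 be nilpotent. The centralizer Z_H(e) is smooth. Each maximal torus of the normalizer of k̄e contains a unique cocharacter φ associated to e. The element e has φ-weight 2, and

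$$[e,\mathfrak h_{\varphi=j}]=\mathfrak h_{\varphi=j+2}\qquad(j\ge0).$$

The group Z_H(e) ∩ Z_H(φ) is a reductive Levi factor of Z_H(e).

**(T6) Springer theory in good characteristic** [L1], [L2, §24]. Springer fibres have no odd cohomology. A pair (e,ρ), with ρ an irreducible representation of A(e) not occurring in H^*(ℬ_e), belongs to the series of a cuspidal pair of a Levi subgroup other than a torus.

A group with connected centre has a cuspidal pair only if each simple factor is of one of these types:

- B_m with 2m+1 a square;
- C_m with m even and triangular;
- D_m with 2m a square and 4 | m;
- G₂, F₄ or E₈.

In the last three types, the unique cuspidal pair is the sign character on G₂(a₁), F₄(a₃) or E₈(a₇), respectively. This character does not occur in H^*(ℬ_e).

## 3. Sums over attracting subspaces

In this section p is arbitrary. The pair (G,V) is any representation with a form as at the start of §1, and with no zero T-weight.

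Call a cocharacter λ of T *generic* if it pairs nontrivially with every root of G and every weight of V. Distinct weight spaces are orthogonal, so $V_{\lambda>0}^\perp=V_{\lambda<0}$.

Fix y with a slice, and let a: G×S_y → V be the associated smooth map. Put 𝒦 = Ra_*Λ, a G-equivariant complex, and define

$$\kappa(x,y)=(-1)^rq^N\operatorname{tr}(F\mid\mathcal K_x).$$

This is a G(k)-invariant function of x ∈ V(k).

**Proposition 5.**

(i) If x has a slice, then κ(x,y) = (−1)^r q^N t(I_{x,y}).

(ii) For every generic λ,

$$\sum_{x\in V_{\lambda>0}(k)}\kappa(x,y)=\sum_{x\in V_{\lambda>0}(k)}K(x,y).$$

*Proof.* (i) Let b: I_{x,y} → S_x be the projection. The base change of a along the smooth map G×S_x → V is isomorphic to id_G × b. Smooth base change, followed by restriction to {1}×S_x, gives σ_x^*𝒦 ≅ Rb_*Λ. This complex is 𝔾_m-equivariant, so the contraction lemma gives

$$\mathcal K_x\cong R\Gamma(S_x,Rb_*\Lambda)=R\Gamma(I_{x,y},\Lambda).$$

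(ii) Write $W^+=V_{\lambda>0}$, $W^-=V_{\lambda<0}$ and w = dim W⁺. Since a is smooth, Y = a⁻¹(W⁻) is smooth of codimension w in G×S_y. By (T2), base change for i^! and Ra_*, and purity,

$$R\Gamma_c(W^+,\mathcal K)\cong R\Gamma(W^-,i_-^!Ra_*\Lambda)\cong R\Gamma(Y,\Lambda)(-w)[-2w].$$

The trace formula now gives

$$\sum_{x\in W^+(k)}\kappa(x,y)=(-1)^rq^{N+w}\,t(Y).\tag{1}$$

Let B be the Borel subgroup of G whose roots are negative on λ. It preserves W⁻, so Y is a B-torsor over the smooth variety

$$\overline Y=\{(Bg,s)\in(B\backslash G)\times S_y:\ g\sigma_y(s)\in W^-\}.$$

By Lang's theorem, #Y = #B · #Ȳ over every finite extension of k. Hence (T1) gives t(Y) = (1−q)^r t(Ȳ).

The projection Ȳ → S_y is proper. It is equivariant for the action z·(Bg,s) = (Bgμ_y(z)⁻¹, z·s). By the contraction lemma and proper base change, Ȳ has the cohomology of the central fibre

$$X=\{Bg:\ gy\in W^-\}.$$

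Since X is projective, t(Ȳ) = #X(k). As |B(k)| = q^N(q−1)^r, the right side of (1) equals

$$q^w\,|B(k)|\,\#X(k)=q^w\,\#\{g\in G(k):gy\in W^-\}.$$

By orthogonality of characters, this is $\sum_{x\in W^+(k)}\sum_g\psi([x,gy])=\sum_{x\in W^+(k)}K(x,y)$. ∎

Let 𝒞 be the space of G(k)-invariant functions on V(k) whose sum over $V_{\lambda>0}(k)$ vanishes for every generic λ. Proposition 5 says that

$$K(\cdot,y)-\kappa(\cdot,y)\in\mathcal C.\tag{2}$$

Poisson summation exchanges $V_{\lambda>0}$ and $V_{\lambda<0}$, so the Fourier transform preserves 𝒞.

## 4. The space 𝒞

Return to the graded setting of §1.2. For the induction, we also allow H to be a Levi subgroup, containing T, of one of the groups there.

**Lemma 6.** For every e ∈ V(k) there is a k-cocharacter μ of G that fixes e and has the following properties.

(i) The point e has a slice of dimension d − dim Ge.

(ii) Every point of $e+V_{\mu<0}(k)$ is G(k)-conjugate to e.

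(iii) If μ is central in H, then Ge is open in V and affine, and π₀G_e = A(e).

*Proof.* The torus γ(𝔾_m) normalizes k̄e. Choose a maximal torus of the normalizer that contains it and is defined over k. The associated cocharacter φ in this torus is defined over k, by uniqueness, and it commutes with γ.

Put μ = 2γ − φ. Then μ fixes e. Taking γ-homogeneous parts in (T5) gives

$$[(\mathfrak h_0)_{\mu=i},\,e]=V_{\mu=i}\qquad(i\le0).\tag{3}$$

(i) Choose a μ-stable complement S to [𝔥₀,e] in V, and put σ(s) = e + s. By (3), the weights on S are positive. The map G×S → V is smooth at (1,0). Its smooth locus has the form G×S′, where S′ is open, 𝔾_m-stable and contains 0. Thus S′ = S.

The group G_e is smooth, being the fixed locus of γ in the smooth group Z_H(e). Therefore dim S = d − dim Ge.

(ii) After conjugating by G(k), we may assume that μ lies in T. Take a nonzero $v\in V_{\mu<0}(k)$, and let v_i be its nonzero component of largest weight. By (3), there is ξ ∈ 𝔥₀(k) of weight i with [ξ,e] = −v_i. The product of the root elements corresponding to the components of ξ sends e + v to e + v′, where v′ has only weights less than i. Repeating this removes v.

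(iii) If μ is central, then (3) gives [𝔥₀,e] = V, so Ge is open. Also G = Z_H(φ), so G_e is a reductive Levi factor of Z_H(e). Hence G/G_e is affine and π₀G_e = A(e). ∎

Recall that a nilpotent element is *distinguished* if every torus centralizing it is central in H.

**Proposition 7.**

(a) If every element of V(k̄) is full, then 𝒞 = 0.

(b) If V = V_n, then 𝒞 = ℂ·sgn.

*Proof.* We use induction on dim H. The case V = 0 is trivial, so assume V ≠ 0. In both (a) and (b), every non-distinguished element of V(k̄) is full. In case (b) this follows from (T6), because no proper Levi subgroup of G₂, F₄ or E₈, other than a torus, has a cuspidal pair.

*Step 1: support.* Let f ∈ 𝒞 and e ∈ V(k). Suppose that the cocharacter μ of Lemma 6 is not central in H. We show that f(e) = 0.

We may assume that μ lies in T. The proper Levi subgroup L = Z_H(μ) has degree-one piece Z = V^μ. Every z ∈ Z(k̄) is non-distinguished in H, hence full in H.

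Such a z is also full in L. Indeed, A_L(z) → A_H(z) is injective, because the centralizer of a torus in a connected group is connected. Moreover, ℬ_z^μ is a disjoint union of copies of the Springer fibre for L. So (T3) gives the claim.

By induction, the space 𝒞 for (L∩G, Z) is zero. Define an invariant function on Z(k) by

$$f^\mu(z)=\sum_{v\in V_{\mu<0}(k)}f(z+v).$$

Let λ be generic for (L∩G, Z). For large j, the cocharacter λ − jμ is generic for (G,V), and

$$V_{\lambda-j\mu>0}=Z_{\lambda>0}\oplus V_{\mu<0}.$$

Thus f^μ has zero sum over every $Z_{\lambda>0}(k)$, and so f^μ = 0. By Lemma 6(ii), f^μ(e) is a positive multiple of f(e). Hence f(e) = 0.

Consequently, either 𝒞 = 0, or V has an open affine orbit O = Ge, with π₀G_e = A(e), that supports every member of 𝒞. Assume the latter.

*Step 2: O cannot meet both $V_{\lambda>0}$ and $V_{\lambda<0}$.* Since O is affine and does not contain 0, its complement is a hypersurface Δ = 0 through 0. Since G is connected, Δ(gx) = χ(g)Δ(x) for some character χ.

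If $x\in O\cap V_{\lambda>0}$, then $\Delta(\lambda(z)x)=z^{\langle\chi,\lambda\rangle}\Delta(x)$ vanishes at z = 0. Hence ⟨χ,λ⟩ > 0. A point of $O\cap V_{\lambda<0}$ would give the opposite inequality.

*Step 3: orthogonality.* For generic λ, let B_λ be the Borel subgroup of G whose roots are positive on λ. Consider the proper map

$$\pi_\lambda:\ G\times^{B_\lambda}V_{\lambda>0}\longrightarrow V.$$

The γ-fixed locus in the flag variety of H is a disjoint union of flag varieties of G. Accordingly, ℬ_e^γ is a disjoint union of fibres π_λ⁻¹(e), and every generic λ is represented up to G-conjugacy. By (T3), a representation of A(e) occurs in H^*(ℬ_e) if and only if it occurs in some H^*(π_λ⁻¹(e)).

Let ℒ be a Frobenius-stable irreducible equivariant local system on O whose representation occurs in this way. Over k̄, the perverse sheaf IC(V,ℒ) is then a constituent of a perverse cohomology sheaf of Rπ_{λ*}Λ for some λ. By (T4), its Fourier transform is supported on $G\cdot V_{\lambda<0}$. This set misses O by Step 2, because O meets $V_{\lambda>0}$.

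Let u be the trace function of IC(V,ℒ). We have shown that û vanishes on O(k). For f ∈ 𝒞, both f and f̂ are supported on O(k). Plancherel's formula therefore gives

$$\sum_{x\in O(k)}f(x)u(x)=q^d\sum_y\widehat f(y)\,\widehat u(-y)=0.\tag{4}$$

*Step 4: conclusion.* The trace functions of the Frobenius-stable irreducible equivariant local systems form a basis of the invariant functions on O(k). In case (a), equation (4) applies to all of them, so f = 0.

In case (b), take e to correspond to the split algebra k^n. The rational orbit attached to the class of h ∈ 𝔖_n has $|G(k)|/|Z_{\mathfrak S_n}(h)|$ points. So (4) and (T6) say that f is orthogonal, as a class function, to every irreducible character except the sign character. Thus 𝒞 ⊂ ℂ·sgn.

Conversely, the trace formula gives

$$\#(G/B_\lambda)(k)\sum_{x\in V_{\lambda>0}(k)}\operatorname{sgn}(x)=\frac{|G(k)|}{n!}\sum_{h\in\mathfrak S_n}\operatorname{sgn}(h)\operatorname{tr}\big(hF\mid R\Gamma(\pi_\lambda^{-1}(e))\big).$$

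The right side vanishes, because the sign character does not occur in H^*(ℬ_e). Hence sgn ∈ 𝒞. ∎

This also explains why the subspace method of [TT] works. In case (a), the orbit-count vectors of the subspaces $V_{\lambda>0}$ span the whole space. In case (b), they span a hyperplane.

## 5. Proofs of Theorems 1 and 4(a)

*Proof of Theorem 1.* Slices exist by Lemma 6. Part (a) follows from (2) and Propositions 5(i) and 7(a).

For (b), fix a slice at each point. The kernel K − κ is symmetric, because I_{x,y} ≅ I_{y,x}. By (2) and Proposition 7(b), there is a constant c with

$$K(x,y)-\kappa(x,y)=c\operatorname{sgn}(x)\operatorname{sgn}(y).\tag{5}$$

The Fourier transform preserves 𝒞, and sgn is even. Fourier inversion then gives $\widehat{\operatorname{sgn}}=\varepsilon q^{-d/2}\operatorname{sgn}$ for some ε = ±1.

By Proposition 5(i) and symmetry, t(I_{x,y}) does not depend on the slices. At a nonsingular point we may take the slice to be a single point. Since r is even, for x, y ∈ O(k) we get

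$$\kappa(x,y)=q^N\,\#\{g\in G(k):gy=x\}.$$

Fix y ∈ O(k), multiply (5) by sgn(x), and sum over x. Using |O(k)| = |G(k)|, we obtain c = εq^{d/2} − q^N.

To find ε, take x split and y nonsingular and nonsplit. Then κ(x,y) = 0, so K(x,y) = ±c. But K(x,y) is |G_x(k)| = n! times an algebraic integer. Hence 3 divides c. Since p ≠ 3 and d = 2N + r,

$$\varepsilon q^{r/2}\equiv1\pmod 3.$$

As r/2 = 1, 2, 4 for n = 3, 4, 5, this gives the stated values of ε. In particular, it explains why ε depends on q mod 3 only in the cubic case.

For (c), note that Levi subgroups of H have connected centre. The smallest classical types listed in (T6) are B₄, C₆ and D₈, and none of the listed classical types occurs in a Levi subgroup of the groups in (c). So an element e ∈ V(k̄) that is not full must lie in G₂(a₁), F₄(a₃) or E₈(a₇), with H of the same type.

Such an e is distinguished. The cocharacter μ = 2γ − φ of Lemma 6, constructed over a finite extension of k, fixes e and is therefore trivial. Thus 2γ = φ and V = V_n. ∎

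*Proof of Theorem 4(a).* Use the slices of Lemma 6(i). Then I_{x,y} has dimension

$$D=\dim G_x+d-\dim Gy.$$

It is cut out by boundedly many equations of bounded degree, so its Betti numbers are bounded [Ka]. By Deligne's bounds and duality, its Frobenius eigenvalues have absolute value at most q^D. Also |G_x(k)| ≫ q^{dim G_x}.

The sign term of Theorem 1(b) contributes nothing to f̂, by the hypothesis on f. Therefore

$$\widehat f(y)=q^{-d}\sum_{x\in G(k)\backslash V(k)}f(x)\frac{\kappa(x,y)}{|G_x(k)|},$$

and each term contributes O(q^{N − dim Gy}).

By Proposition 7, the number of rational orbits is at most one more than the number of subspaces $V_{\lambda>0}$, so it is bounded. This proves the pointwise estimate. The orbit of y has O(q^{dim Gy}) points, which gives the L¹ estimate. ∎

## 6. Splitting types

We use the parametrization of Gorenstein algebras due to Casnati–Ekedahl and Casnati, in the form proved over ℤ in [LVW, §§3–4]. For n = 3, 4, 5, there is an invariant open set U ⊂ V_n such that [U/G] is the stack of finite locally free Gorenstein algebras of degree n. In this presentation G is, respectively,

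$$\mathrm{GL}_2,\qquad\{(g,h)\in \mathrm{GL}_3\times \mathrm{GL}_2:\det g=\det h\},\qquad\{(g,h)\in \mathrm{GL}_4\times \mathrm{GL}_5:(\det g)^2=\det h\}.$$

The étale locus is O, the complement of the discriminant hypersurface; see [Bh] for n = 5.

**Lemma 8.** Let p be arbitrary, and let x have type α = (f₁^{e₁} ⋯ f_h^{e_h}). Put $k_i=\mathbb F_{q^{f_i}}$. Let S ≅ 𝔸^n be the k-space of tuples (F_i), where F_i is a monic polynomial of degree e_i over k_i. Then there is a slice σ: S → U at x such that σ((F_i)) defines the algebra ∏k_i[u]/(F_i).

*Proof.* The family ∏k_i[u]/(F_i) defines a map S → [U/G].

This map is smooth. Indeed, S is open and closed in the Hilbert scheme of the smooth affine curve $C=\coprod_i\mathbb A^1_{k_i}$. Consider a deformation of a finite flat scheme over a square-zero thickening. An embedding of the original scheme in C lifts to a morphism, because C is smooth. The lift is an embedding by Nakayama's lemma.

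Scaling u makes the family 𝔾_m-equivariant, with positive weights on S. Thus 𝒫 = S ×_{[U/G]} U is a 𝔾_m-equivariant G-torsor on S, and 𝒫 → U is smooth and 𝔾_m-invariant.

By the description of G, this torsor amounts to one equivariant vector bundle, or to two with an isomorphism between powers of their determinants. Finitely generated graded projective modules over k[S] are graded free, and the units of k[S] are constant. Hence 𝒫 ≅ 𝒫₀ × S equivariantly.

The algebra at 0 is that of x, so we may choose a k-point of 𝒫₀ mapping to x. This identifies 𝒫₀ with G, with 𝔾_m acting through a cocharacter. The restriction of 𝒫 → U to {1}×S is the required map σ. ∎

*Proof of Theorem 2.* Use the slices of Lemma 8. Since dim G = d, the variety I_{x,y} has dimension 2n. A rational point of it consists of two tuples of polynomials and an isomorphism between their algebras.

By unique factorization, P_{ατ}(q) counts the tuples whose algebra has type τ. That algebra has A_τ(q) automorphisms: one permutes isomorphic local factors, applies automorphisms of the coefficient fields, and chooses the images of the uniformizers. Hence

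$$\#I_{x,y}(k)=\sum_\tau A_\tau(q)P_{\alpha\tau}(q)P_{\alpha'\tau}(q).$$

If m ≡ −1 mod 60, extending scalars to $\mathbb F_{q^m}$ preserves α and α′. The same formula then holds with q^m in place of q. Now apply (T1) and Theorem 1(b). ∎

**Example.** Let x and y both have type (1²1⋯1). Only three types τ occur: the type of x, the split type, and the type (21⋯1). We find

$$\#I_{x,y}(k)=q^{2n-2}(n-2)!\Big((q-1)+\tfrac{n^2-n+2}{4}(q-1)^2\Big).$$

Since |G_x(k)| = (n−2)!(q−1), Theorem 2 gives

$$\sum_{x'\in G(k)x}\psi([x',y])=q^N\Big(\tfrac{n^2-n+2}{4}(q-1)-q\Big).$$

For n = 3 and 4 this is q(q−2) and q⁴(5q−7)/2, in agreement with the tables of [TT]. For n = 5 it is q¹⁶(9q−11)/2.

## 7. Null cones and the singular quintic set

The following lemma unwinds the Hesselink stratification, in the manner of the Harder–Narasimhan recursion.

**Lemma 9.** Let M be a split connected reductive k-group with N positive roots. Let V be any representation of M, with null cone 𝒩. On V(k), the function $1_{\mathcal N}$ is a sum of O(q^N) terms ±1_{gW}. Here g ∈ M(k) and $W=V_{\lambda>c}$, where λ is a rational cocharacter of a fixed split maximal torus and c ∈ ℚ.

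*Proof.* We use the following form of the Kempf–Hesselink–Kirwan–Ness stratification, valid over finite fields [Ke, He, CP]. The set 𝒩(k)∖{0} is a disjoint union of strata indexed by pairs (λ,c), taken from a finite set that depends only on the root datum and the weights. The stratum of (λ,c) is

$$\coprod_{g\in M(k)/P_\lambda(k)}g\big((Z\setminus\mathcal N')+V_{\lambda>c}\big)(k).$$

Here P_λ is the parabolic subgroup of λ, and $Z=V_{\lambda=c}$. The set 𝒩′ is the null cone in Z of a split connected reductive subgroup M′ ⊂ Z_M(λ). This subgroup has the same roots as Z_M(λ) and rank one less.

We use induction on the rank. The subspace {0} has the required form, which also settles rank zero. In a stratum, write

$$1_{(Z\setminus\mathcal N')+V_{\lambda>c}}=1_{V_{\lambda\ge c}}-1_{\mathcal N'+V_{\lambda>c}},$$

and expand $1_{\mathcal N'}$ by induction. The subspace $V_{\lambda\ge c}$ has the required form. So do the others, because M′ preserves $V_{\lambda>c}$ and

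$$Z_{\lambda'>c'}\oplus V_{\lambda>c}=V_{j\lambda+\lambda'>jc+c'}\qquad(j\gg0).$$

If M′ has N′ positive roots, the stratum contributes $O(q^{\dim M/P_\lambda}q^{N'})=O(q^N)$ terms. ∎

*Proof of Theorem 4(b).* The Fourier transform of the indicator function of a subspace has L¹ norm exactly 1. Apply Lemma 9. ∎

*Proof of Theorem 3.* The singular set of V₅ is the null cone of M = SL₄×SL₅. Indeed, Disc is a homogeneous M-invariant of degree 40. If P is any homogeneous M-invariant of degree j > 0, then P⁴⁰/Disc^j is G-invariant on the open orbit and hence constant. So P vanishes wherever Disc does.

Since G contains the scalars, each subspace in Lemma 9 equals $V_{\lambda>0}$ for some generic cocharacter λ of G. The same is true of V itself. Thus 1_O is a linear combination of indicator functions of G(k)-translates of such subspaces.

Proposition 5 holds in every characteristic. So for any y with a slice (S,σ),

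$$|G(k)|\,q^{40}\,\widehat{1_O}(y)=\sum_{x\in O(k)}K(x,y)=q^{16}\sum_{x\in O(k)}t(I_{x,y}),\tag{6}$$

where the slice at each x ∈ O(k) is a single point.

Let x₀ correspond to the split algebra k⁵. Then $I_{x_0,y}\to\sigma^{-1}O$ is an 𝔖₅-torsor. If x has the class of h ∈ 𝔖₅, then I_{x,y} is its twist by h. Using the orbit sizes, we get

$$\sum_{x\in O(k)}t(I_{x,y})=\frac{|G(k)|}{120}\sum_{h\in\mathfrak S_5}\operatorname{tr}\big(hF\mid R\Gamma(I_{x_0,y})\big)=|G(k)|\,t(\sigma^{-1}O).$$

Together with (6) and Ψ = 1 − 1_O, this proves the first formula. Slices exist at all points for p ≥ 7 by Lemma 6.

If y has a splitting type, use the slice of Lemma 8. Then σ⁻¹O consists of the tuples of squarefree polynomials. Over 𝔽_Q, the number of monic squarefree polynomials of degree e is Q for e = 1, and Q^e − Q^{e−1} for e ≥ 2. Applying (T1) with m ≡ −1 mod 60 gives

$$t(\sigma^{-1}O)=\prod_{i:\ e_i\ge2}(1-q^{f_i}).$$

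Finally, Theorem 4(b) bounds the L¹ norm by O(q¹⁶). There are |G(k)| ≫ q⁴⁰ nonsingular points y, and each has $|\widehat\Psi(y)|=q^{-24}$. This gives the matching lower bound. ∎
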